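\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\title{Sharp moment conditions for the space-split sensitivity algorithm and for linear response in mostly contracting systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chandramoorthy and J\'ez\'equel proved that the space-split sensitivity (S3) algorithm computes linear response for Anosov diffeomorphisms. We extend this result to partially hyperbolic attractors with a unique $u$-Gibbs state and a mostly contracting center, under optimal conditions. Let $\kappa$ be the supremum of the $p$ for which the $p$-th moments of the center-stable derivative decay exponentially. If $\kappa>1$, then Ruelle's series converges and equals the S3 formula. The response has a Taylor expansion of every order $s<\kappa$ when the center is one-dimensional, and of every order $s\le\kappa/2$ in general. Examples show that none of these ranges can be enlarged. In particular, linear response always holds when $\kappa\ge2$, but it can fail for $\kappa$ arbitrarily close to $2$, even though Ruelle's series converges exponentially fast.
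\end{abstract}

\section{Introduction}

\emph{Linear response} is the differentiability of the statistics of a dynamical system with respect to a parameter. For hyperbolic attractors, the derivative is given by a series due to Ruelle \cite{Rue97}, whose terms are integrals of exponentially large functions. The space-split sensitivity (S3) algorithm \cite{CW22,SW21} rewrites this series in a form suited to ergodic averaging. Chandramoorthy and J\'ez\'equel \cite[Theorem 2]{CJ22} proved that it is correct for transitive Anosov diffeomorphisms, and sketched the case of hyperbolic attractors. The related formulas of \cite{Ni20,NT23} are also proved under uniform hyperbolicity.

In this paper, contraction is only required on average. Two questions then separate: whether the algorithm converges, and whether its limit is a derivative. We find the exact moment condition for each of them. The results are stated in \S\ref{sec:algorithm}, after a description of the setting.

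\subsection{Linear response of mostly contracting attractors}

Let $r>2$, let $M$ be a smooth Riemannian manifold and let $U\subseteq M$ be open and relatively compact. Let $\phi$ be a $\cC^r$ embedding of a neighbourhood of $\overline U$ with $\phi(\overline U)\subseteq U$. The case $U=M$ is allowed. We assume that the attractor $K=\bigcap_{n\ge0}\phi^n(U)$ is partially hyperbolic: there are a continuous invariant splitting $T_KM=E_u\oplus E_{cs}$ into non-trivial bundles and constants $C>0$, $\lambda<1$ such that
\begin{equation}\label{eq:PH}
\max\big(1,\|\dd_x\phi^n|E_{cs}\|\big)\,\|(\dd_x\phi^n|E_u)^{-1}\|\le C\lambda^n\qquad(x\in K,\ n\ge0).
\end{equation}
We say that \emph{the center is one-dimensional} if $E_{cs}$ is the sum of an invariant line bundle and of an invariant bundle, possibly trivial, that this line bundle dominates.

The bundle $E_u$ is tangent to a lamination of $K$ by uniformly $\cC^r$ unstable leaves \cite{HPS77}. A \emph{$u$-Gibbs state} is an invariant probability measure whose conditionals on these leaves are absolutely continuous. Our standing assumption is:
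\begin{quote}
\textbf{(MC)} $\phi$ has a unique $u$-Gibbs state $\mu$ on $K$, and the Lyapunov exponents of $\mu$ along $E_{cs}$ are negative.
\end{quote}
Then $\mu$ is ergodic and is the physical measure of $\phi$ \cite{BV00}. We do not assume that it is mixing.

Let $(t,x)\mapsto\phi_t(x)$ be $\cC^r$, with $\phi_0=\phi$. We will see that, for small $t$, the map $\phi_t$ has a unique $u$-Gibbs state $\mu_t$ in $U$. With $X=\partial_t\phi_t|_{t=0}\circ\phi^{-1}$, Ruelle's candidate for the derivative of $t\mapsto\mu_t(f)$ at $0$ is
\[
\Psi_\phi(X,f)=\sum_{n\ge0}\mu\big(X(f\circ\phi^n)\big).
\]

Dolgopyat \cite{Dol00} proved exponential mixing and H\"older dependence of $\mu$ for a class of mostly contracting diffeomorphisms in dimension three. He asked whether the dependence is smooth \cite[Question 13.3]{Dol00}. Zhang \cite{Zha18} gave counterexamples with arbitrarily small H\"older exponent, and noted that no non-trivial mostly contracting system was known to have linear response. Positive results for partially hyperbolic systems include those for an isometric center \cite{Dol04,Zha18} and for families of skew products \cite{AB26,DH26}. The closest results to ours are about iterated function systems that contract on average. Kloeckner \cite{Klo19} obtained Lipschitz dependence of the stationary measure, and Fu \cite{Fu26} proved differentiability of order $k$ for affine systems on the line under a $k$-th moment condition. These works do not cover perturbations of a diffeomorphism, which move the unstable leaves.

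\subsection{The S3 algorithm}\label{sec:algorithm}

Given a vector field $X$ and an observable $f$, the algorithm proceeds as follows \cite{CJ22}.

\textbf{Step 1:} Compute the orthogonal projector $\cQ$ on $E_u$, and set $\cP=I-\cQ$.

\textbf{Step 2:} Compute $V=\sum_{k\ge0}(\cP\phi_*)^kX$ and $Y=\cQ\phi_*V$. Then $Y$ is tangent to $E_u$ and $X=Y+V-\phi_*V$.

\textbf{Step 3:} Compute $\rho_Y$ such that $\mu(Yg)=\mu(g\rho_Y)$ for every $\cC^1$ function $g$.

\textbf{Step 4:} Evaluate $\mu(Vf)+\sum_{n\ge0}\mu(\rho_Y\,f\circ\phi^n)$ by ergodic averages.

\medskip
Without uniform contraction, $V$ need not be bounded. Its size is governed by the submultiplicative sequence
\[
A_0=1,\qquad A_n(x)=\|\cP(\phi^nx)\,\dd_x\phi^n\|,
\]
which is comparable to $\|\dd_x\phi^n|E_{cs}\|$. In analogy with Kesten's exponent \cite{Kes73}, we define
\begin{align*}
\kappa&=\sup\big\{p>0:\ \mu(A_n^p)\text{ decays exponentially in }n\big\},\\
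\kappa_*&=\sup\Big\{p>0:\ \text{for some }N,\ \mu\Big(\prod_{l<n}A_N^p\circ\phi^{lN}\Big)\text{ decays exponentially in }n\Big\}.
\end{align*}
By Jensen's inequality both sets are intervals, and by submultiplicativity $N$ may be replaced by any of its multiples. We have $0<\kappa_*\le\kappa\le\infty$; positivity is proved in Proposition \ref{prop:spectral}. If the center is one-dimensional, then $\prod_{l<n}A_N\circ\phi^{lN}\le C^nA_{nN}$ with $C$ independent of $N$, so $\kappa_*=\kappa$. For a transitive Anosov diffeomorphism or hyperbolic attractor, (MC) holds and $\kappa_*=\kappa=\infty$. Our first result thus contains \cite[Theorem 2]{CJ22}.

\begin{thm}\label{thm:S3}
Assume \textup{(MC)} and $\kappa>1$. Let $X$ and $f$ be $\cC^{1+\alpha}$ for some $\alpha>0$. For $1\le p<\kappa$, the series defining $V$ converges exponentially fast in $L^p(\mu)$, and $\rho_Y$ exists and belongs to $L^p(\mu)$. Moreover,
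\begin{equation}\label{eq:S3}
\Psi_\phi(X,f)=\mu(Vf)+\sum_{n\ge0}\mu(\rho_Y\,f\circ\phi^n),
\end{equation}
and the series on both sides converge exponentially fast.
\end{thm}

In particular, Birkhoff's theorem applies to each integral in Step 4. To identify \eqref{eq:S3} with a derivative, we need a second result. We say that $t\mapsto\mu_t(f)$ has an \emph{expansion of order $s$} if $\mu_t(f)=Q(t)+o(|t|^s)$ as $t\to0$, for a polynomial $Q$ of degree at most $s$.

\begin{thm}\label{thm:response}
Assume \textup{(MC)}. For small $t$, the map $\phi_t$ has a unique $u$-Gibbs state $\mu_t$ in $U$. Let $f$ be $\cC^{r-1}$ and let $0<s<r-1$ satisfy
\[
s\le\kappa/2\qquad\text{or}\qquad s<\kappa_*.
\]
Then $t\mapsto\mu_t(f)$ has an expansion of order $s$. If $s\ge1$, its derivative at $0$ is given by \eqref{eq:S3}.
\end{thm}

Hence the S3 algorithm computes linear response as soon as $\kappa\ge2$, and as soon as $\kappa>1$ if the center is one-dimensional. It is tempting to expect that $\kappa>1$ always suffices. This is false, and all the thresholds above are exact.

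\begin{thm}\label{thm:sharp}
Let $p>0$. In each of the following cases, there are a $\cC^\infty$ family $\phi_t$, with $\phi_0$ satisfying \textup{(MC)}, and a $\cC^\infty$ function $f$ with the stated properties.
\begin{enumerate}[label=(\alph*)]
\item The center is one-dimensional, $\kappa=p$, and $t\mapsto\mu_t(f)$ has no expansion of order $p$. Moreover $V\notin L^p(\mu)$. If $p=1$, Ruelle's series diverges for some smooth observable.
\item For a prescribed $s>p/2$, we have $\kappa\ge p$, and $t\mapsto\mu_t(f)$ has no expansion of order $s$.
\end{enumerate}
\end{thm}

Taking $1<p<2$ and $s=1$ in (b) gives systems for which Ruelle's series and the S3 algorithm converge exponentially fast, while linear response fails.

\begin{remark}
Theorems \ref{thm:response} and \ref{thm:sharp} give the optimal answer to Dolgopyat's question in terms of $\kappa$. Linear response holds on open sets of maps for which $E_{cs}$ is not uniformly contracted (Remark \ref{rem:open}). We do not claim that the moment conditions are necessary for each individual system. Also, our expansions are at $t=0$: the hypotheses concern only $\mu$, and say nothing about the moments of $\mu_t$.
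\end{remark}

\begin{remark}
The norms of \S\ref{sec:spectral} are adapted from Gou\"ezel--Liverani \cite{GL06} and Demers--Liverani \cite{DL08}, and the stability argument is in the spirit of \cite{KL99}. The use of a small H\"older exponent to exploit a negative Lyapunov exponent goes back to Le Page \cite{LP82}. The idea of comparing perturbed and unperturbed unstable leaves over a finite time comes from \cite{Dol04}. The main new ingredients are a weighted shadowing estimate that needs only moments with respect to $\mu$, and the example in Theorem \ref{thm:sharp}(b).
\end{remark}

The paper is organized as follows. In \S\ref{sec:spectral}, we prove an equidistribution estimate that is uniform in $t$. We prove Theorem \ref{thm:S3} in \S\ref{sec:decomposition}, Theorem \ref{thm:response} in \S\ref{sec:response} and Theorem \ref{thm:sharp} in \S\ref{sec:sharp}.

\section{Spectral estimates for Koopman operators}\label{sec:spectral}

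The goal of this section is Proposition \ref{prop:spectral}. We may assume $r<\infty$. We fix $0<\alpha\le\min(1/2,r-2)$, small enough that $X$ and $f$ are $\cC^{1+\alpha}$. Constants $C$, $\theta<1$ and $\Lambda>1$ may change from line to line. They do not depend on $n$, on $t$, or on the points and discs under consideration.

\subsection{Admissible discs}

Embed a neighbourhood of $\overline U$ isometrically in some $\R^D$. Compose $\phi_t$ and $f$ with the nearest point projection on $M$, and extend them to $\R^D$ with bounded derivatives. Add the normal bundle of $M$ to $E_{cs}$. This changes none of $K$, $A_n$, $V$ and $\rho_Y$. We only invert $\phi$ on $K$.

Let $d_u=\dim E_u$. For a $d_u$-plane $P$, set $\hat\phi_t(x,P)=(\phi_tx,\dd_x\phi_tP)$. Let $A_n^t(x,P)$ be the norm of $\dd_x\phi_t^n$ followed by the orthogonal projection on $(\dd_x\phi_t^nP)^\perp$. This is again submultiplicative. Let $\widehat K_\eta$ be the closed $\eta$-neighbourhood of $\widehat K=\{(x,E_u(x)):x\in K\}$, and let $\hat\mu$ be the lift of $\mu$ to $\widehat K$. By \eqref{eq:PH}, the set $\widehat K$ is an attractor of $\hat\phi$. We can thus fix $\eta$ and $n_0$ such that, for small $t$, we have $\hat\phi_t^n(\widehat K_\eta)\subseteq\widehat K_{\eta/4}$ for $n\ge n_0$, and, after increasing $\lambda<1$,
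\begin{equation}\label{eq:PHt}
\max(1,A_n^t(x,P))\,\|(\dd_x\phi_t^n|P)^{-1}\|\le C\lambda^n\qquad(n\ge0)
\end{equation}
at all points of the forward orbits of $\widehat K_\eta$.

Let $B_a$ be the closed ball of radius $a$ in $\R^{d_u}$. Given $H$ and $\delta$, let $\Sigma$ be the set of $\cC^2$ maps $\gamma:B_{3\delta}\to\R^D$ such that the singular values of $\dd\gamma$ lie in $[1/2,2]$, $|\dd^2\gamma|\le H$, and $\hat\gamma=(\gamma,\operatorname{im}\dd\gamma)$ takes values in $\widehat K_\eta$. Define $\Sigma'$ in the same way with $\widehat K_{\eta/2}$. We write
\[
\ell_{\gamma,g}(u)=\int u(\gamma(y))\,g(y)\,\dd y.
\]

\begin{lemma}\label{lem:cut}
One can choose $H$, $n_0$ and $\delta\ll\eta$ so that the following holds for $\gamma\in\Sigma$, $n\ge n_0$ and small $t$. The second fundamental form of $\phi_t^n\circ\gamma$ is at most $H/4$. There are finitely many $\cC^2$ embeddings $\sigma_i:B_{4\delta}\to B_{3\delta}$, with images $O_i$, such that:
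\begin{enumerate}[label=(\roman*)]
\item $\phi_t^n\circ\gamma\circ\sigma_i$ parametrizes a graph of slope at most $1/10$ over a plane, and its restriction $\gamma_i$ to $B_{3\delta}$ belongs to $\Sigma'$;
\item each point lies in at most $C$ of the $O_i$, $\operatorname{diam}O_i<\delta/2$, $\|\dd\sigma_i\|\le C\lambda^n$, the function $\log|\det\dd\sigma_i|$ is $C$-Lipschitz, and $\operatorname{diam}\hat\phi_t^j\hat\gamma(O_i)\le C\lambda^{n-j}$ for $0\le j\le n$;
\item there are functions $\chi_i\ge0$, supported in $\sigma_i(B_{\delta/2})$, with $\sum\chi_i=1$ on $B_{2\delta}$ and $\|\chi_i\circ\sigma_i\|_{\Lip}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual construction, as in \cite[\S3]{GL06}; we check that it only needs \eqref{eq:PHt}. The second fundamental form $\mathrm{II}_j$ of $\phi_t^j\circ\gamma$ satisfies
\[
\mathrm{II}_{j+1}(\dd\phi_tv,\dd\phi_tw)=\big(\dd\phi_t\,\mathrm{II}_j(v,w)+\dd^2\phi_t(v,w)\big)^\perp,
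\]
where $\perp$ denotes the normal component. Iterating and using \eqref{eq:PHt} gives $|\mathrm{II}_j|\le C_1\lambda^jH+C_1$, with $C_1$ independent of $H$. Take $H=8C_1$, then $n_0$ large, then $\delta$ small.

Endow $B_{3\delta}$ with the metric induced by $\phi_t^n\circ\gamma$. For this metric $B_{2\delta}$ is at distance at least $10\delta$ from the boundary. Choose a maximal $\delta/10$-separated subset of $B_{2\delta}$, and parametrize the image near each of its points as a graph over the tangent plane. This defines the $\sigma_i$ and gives (i). The multiplicity is bounded by volume comparison. The rest of (ii) follows from the backward contraction in \eqref{eq:PHt} and the bound on $\mathrm{II}_j$, by summing geometric series. For (iii), normalize bump functions that equal $1$ on the balls of radius $\delta/10$.
\end{proof}

If $g$ is supported in $B_{2\delta}$, set $g_i=(\chi_ig)\circ\sigma_i\,|\det\dd\sigma_i|$. Writing $[g]_\omega$ for the H\"older constant, we get, for $\omega=\alpha$ and for $\omega=1$ (the Lipschitz case),
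\begin{equation}\label{eq:push}
\ell_{\gamma,g}(u\circ\phi_t^n)=\sum_i\ell_{\gamma_i,g_i}(u),\qquad
\|g_i\|_\infty+[g_i]_\omega\le C|O_i|\big(\|g\|_\infty+\lambda^{\omega n}[g]_\omega\big).
\end{equation}
Notice that $\sum_i|O_i|\le C$.

We use the following classical facts \cite{PS82}, \cite[Chapter 11]{BDV05}. Every $\phi_t$, with $t$ small, has a $u$-Gibbs state $\nu$ in $U$. The conditional densities of $\nu$ are proportional to a positive function $\varrho$, an infinite product of ratios of unstable Jacobians, and $\log\varrho$ is uniformly $\cC^{r-1}$ on unstable plaques. The curvature of these plaques is at most $C_1$, by the recursion above. Using finitely many lamination boxes and a smooth partition of unity, we can therefore write
\begin{equation}\label{eq:gibbs}
\nu=\int\ell_{\gamma,g}\,\dd\fm(\gamma,g),\qquad\text{with}\qquad\int\gamma_*(\mathrm{Leb}|_{B_{2\delta}})\,\dd\fm\le C\nu.
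\end{equation}
Here $\fm$ is a finite positive measure, the $\gamma\in\Sigma$ are unstable plaques bounded in $\cC^r$, and the $g\ge0$ are supported in $B_\delta$ and bounded in $\cC^{r-1}$.

\subsection{The spectral gap}

For $0<\beta\le1/4$ and $u\in\cC^1_b(\R^D)$, define
\[
|u|_0=\sup_{\gamma\in\Sigma,\ \|g\|_{\cC^\alpha}\le1}|\ell_{\gamma,g}(u)|,\qquad
|u|_\beta=\sup_{\gamma\ne\gamma'\in\Sigma,\ \|g\|_{\Lip}\le1}\frac{|\ell_{\gamma,g}(u)-\ell_{\gamma',g}(u)|}{\|\gamma-\gamma'\|_\infty^\beta},
\]
where $g$ is supported in $B_\delta$. Let $\mathcal B$ be the Hausdorff completion for $\|u\|=|u|_0+|u|_\beta$. We have $\|u\|\le C\|u\|_{\cC^1}$. Let $\cK_tu=u\circ\phi_t$.

\begin{prop}\label{prop:spectral}
We have $\kappa_*>0$. Moreover, there are $\beta>0$ and integers $N,n_*,L\ge1$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\cK_0^N$ is power bounded on $\mathcal B$, with essential spectral radius less than $1$;
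\item for small $t$, the map $\phi_t$ has a unique $u$-Gibbs state $\mu_t$ in $U$, and the operator $\cM_t=L^{-1}\sum_{j=n_*}^{n_*+L-1}\cK_t^j$ satisfies
\[
|\mu(\cM_t^ku)-\mu_t(u)|\le C2^{-k}\|u\|_{\cC^1}\qquad(k\ge1).
\]
\end{enumerate}
\end{prop}

The two parts of (MC) enter the proof through the next two lemmas.

\begin{lemma}\label{lem:cesaro}
For every continuous function $h$ of $(x,P)$,
\[
\frac1n\sum_{j<n}\int h(\hat\phi^j\hat\gamma(y))\,g(y)\,\dd y\longrightarrow\hat\mu(h)\int g,
\]
uniformly in $\gamma\in\Sigma$ and in $g$ supported in $B_{2\delta}$ with $\|g\|_{\cC^\alpha}\le1$.
\end{lemma}

\begin{proof}
We may assume $g\ge0$. Since $\hat\phi^j(\widehat K_\eta)$ converges to $\widehat K$, we may also assume that $h$ depends only on $x$. Take a sequence of data $(\gamma,g,n)$ with $n\to\infty$. By \eqref{eq:push}, the corresponding averages of measures are, up to $o(1)$, integrals of $\ell_{\gamma',g'}$ against positive measures of bounded mass on the set of pairs with $\gamma'\in\Sigma$, $g'\ge0$ and $\|g'\|_{\cC^\alpha}\le1$. This set is precompact in $\cC^1\times\cC^0$. Any limit is carried by discs that lie in $K$ and are tangent to $E_u$, that is, by pieces of unstable leaves. So every limit of the averages is invariant and has absolutely continuous conditionals. By uniqueness, it is a multiple of $\mu$.
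\end{proof}

In the situation of Lemma \ref{lem:cut}, let $\bar A_i=e^{-n}+\sup_{O_i}A_n^t\circ\hat\gamma$, and set
\[
Z_n^t(\beta)=\sup_{\gamma\in\Sigma}\ \sum_{i:\,O_i\cap B_\delta\ne\emptyset}|O_i|\,\bar A_i^{\,\beta}.
\]

\begin{lemma}\label{lem:moment}
For every $\epsilon>0$, there are $N\ge n_0$ and $0<\beta\le1/4$ such that $Z_N^t(\beta)\le\epsilon$ for small $t$.
\end{lemma}

\begin{proof}
Choose $0<c<1$ such that the exponents of $\mu$ along $E_{cs}$ are less than $-2c$. Let $h_m^t=\max(0,2c+m^{-1}\log A_m^t)$. By dominated convergence, $\hat\mu(h_m^0)\to0$ as $m\to\infty$. Cutting an orbit into blocks of length $m$ and averaging over the position of the first cut gives
\[
\frac1N\log A_N^t\le-2c+\frac1N\sum_{j<N}h_m^t\circ\hat\phi_t^j+\frac{Cm}N.
\]
Fix $m$. By Lemma \ref{lem:cut}(ii), the oscillation of this Birkhoff average on $\hat\gamma(O_i)$ tends to $0$ as $N\to\infty$. So, for $N$ large, the average is at least $c/2$ on all of $\hat\gamma(O_i)$ whenever $\bar A_i>2e^{-cN}$. The sets $O_i$ that meet $B_\delta$ lie in $B_{3\delta/2}$. By Lemma \ref{lem:cesaro} and Markov's inequality, those with $\bar A_i>2e^{-cN}$ have total volume at most $C\hat\mu(h_m^0)+o(1)$, where $N\to\infty$ and $t$ is small depending on $N$. We always have $\bar A_i\le\Lambda^N$. Hence, for $b>0$,
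\[
Z_N^t(b/N)\le Ce^{-cb}+\Lambda^b\big(C\hat\mu(h_m^0)+o(1)\big).
\]
Choose $b$, then $m$, then $N$ large.
\end{proof}

\begin{lemma}\label{lem:LY}
There are $\beta$ and $N$ such that, for $n\ge n_0$ and small $t$,
\begin{equation}\label{eq:LY}
\|\cK_t^nu\|\le C2^{-n/N}\|u\|+C|u|_0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:push}, we have $|\cK_t^nu|_0\le C|u|_0$. We claim that
\begin{equation}\label{eq:strong}
|\cK_t^nu|_\beta\le CZ_n^t(\beta)\,|u|_\beta+C_n|u|_0,
\end{equation}
with $C$ independent of $n$ and $\beta$. By Lemma \ref{lem:moment}, we can make $CZ_N^t(\beta)\le1/2$, and \eqref{eq:LY} follows by iteration.

To prove \eqref{eq:strong}, let $\gamma,\gamma'\in\Sigma$, $\Delta=\|\gamma-\gamma'\|_\infty$ and $\|g\|_{\Lip}\le1$. Thanks to the bound on $|\cK_t^nu|_0$, we may assume that $\Delta$ is small depending on $n$. Interpolation gives $\|\gamma-\gamma'\|_{\cC^1}\le C\Delta^{1/2}$. By the inverse function theorem, there are $\sigma_i':B_{3\delta}\to O_i$ such that $\gamma_i'=\phi_t^n\circ\gamma'\circ\sigma_i'$ is a graph over the same disc of the same plane as $\gamma_i$, with
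\[
\|\sigma_i-\sigma_i'\|_{\cC^1}\le C_n\Delta^{1/2},\qquad\|\sigma_i'\|_{\cC^2}\le C_n.
\]
The curvature bound of Lemma \ref{lem:cut} shows that $\gamma_i'\in\Sigma$. Set $g_i'=(\chi_ig)\circ\sigma_i'\,|\det\dd\sigma_i'|$. These functions are supported in $B_\delta$, and $\ell_{\gamma',g}(\cK_t^nu)=\sum_i\ell_{\gamma_i',g_i'}(u)$. The difference $g_i-g_i'$ is $C_n$-Lipschitz and bounded by $C_n\Delta^{1/2}$, so $\|g_i-g_i'\|_{\cC^\alpha}\le C_n\Delta^{1/4}$.

For $y\in\sigma_i'(B_{3\delta})$, Taylor's formula shows that $\phi_t^n\gamma'(y)$ is within $A_n^t(\hat\gamma(y))\Delta+C_n\Delta^2$ of the graph $\phi_t^n\gamma(O_i)$. This graph has small slope, so $\|\gamma_i-\gamma_i'\|_\infty\le2\bar A_i\Delta$. Therefore
\[
|\ell_{\gamma_i,g_i}(u)-\ell_{\gamma_i',g_i'}(u)|\le C|O_i|(\bar A_i\Delta)^\beta|u|_\beta+C_n\Delta^{1/4}|u|_0.
\]
Summing over the at most $C_n$ indices with $O_i\cap B_\delta\neq\emptyset$ gives \eqref{eq:strong}.
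\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spectral}]
Iterating \eqref{eq:push} with $\omega=1$ and using \eqref{eq:gibbs}, we get
\begin{equation}\label{eq:kappa}
\mu\Big(\prod_{l<n}A_N^\beta\circ\phi^{lN}\Big)\le C\big(CZ_N^0(\beta)\big)^n.
\end{equation}
So $\kappa_*>0$ by Lemma \ref{lem:moment}. From now on, $\beta$ and $N$ are those of Lemma \ref{lem:LY}.

Let $\varphi_\epsilon$ be a mollifier supported in the ball of radius $\epsilon\ll\delta$. Let $\cS_\epsilon u$ be $u*\varphi_\epsilon$ times a smooth cutoff, equal to $1$ within distance $\eta/2$ of $K$ and to $0$ beyond $2\eta/3$. Slicing the convolution integral by flat discs of $\Sigma$ gives $\|\cS_\epsilon u\|_{\cC^2}\le C_\epsilon|u|_0$. In particular, $\cS_\epsilon$ is compact on $\mathcal B$.

Let $v=u-\cS_\epsilon u$. The $\epsilon$-translates of a disc $\gamma\in\Sigma'$ belong to $\Sigma$, so for such a disc
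\[
|\ell_{\gamma,g}(v)|\le\min\big(\epsilon^\beta\|g\|_{\Lip}|u|_\beta,\ 2\|g\|_{\cC^\alpha}|u|_0\big).
\]
Given $\|g\|_{\cC^\alpha}\le1$, mollification at scale $\delta\lambda^n$ gives $g=g'+g''$, with supports in $B_{2\delta}$ and
\[
\|g'\|_\infty+\lambda^n[g']_1\le C,\qquad\|g''\|_\infty+\lambda^{\alpha n}[g'']_\alpha\le C\lambda^{\alpha n}.
\]
Applying \eqref{eq:push} to both parts, we find $|\cK_t^nv|_0\le C(\epsilon^\beta+\lambda^{\alpha n})\|u\|$. By \eqref{eq:LY}, for $n,n'\ge n_0$,
\[
\|\cK_t^{n+n'}v\|\le\big(C_\epsilon2^{-n'/N}+C\epsilon^\beta+C\lambda^{\alpha n}\big)\|u\|.
\]
We can thus fix $\epsilon$ and $n_1$ such that $\|\cK_t^n(I-\cS_\epsilon)\|\le1/4$ for $n\ge n_1$ and small $t$. Together with \eqref{eq:LY}, this proves (i).

Now let $\|u\|\le1$ and $w=\cS_\epsilon u-\mu(\cS_\epsilon u)$. These functions $w$ are bounded in $\mathcal B$ and precompact in $\cC^0$. Set $w'=L^{-1}\sum_{j=n_0}^{n_0+L-1}\cK_t^jw$. Then $\|w'\|\le C$. By Lemma \ref{lem:cesaro}, $|w'|_0$ is uniformly small when $L$ is large and $t$ is small depending on $L$. With $n_*=n_0+n_2$, \eqref{eq:LY} gives
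\[
\|\cM_tw\|=\|\cK_t^{n_2}w'\|\le C2^{-n_2/N}+C|w'|_0.
\]
Choose $n_2\ge\max(n_0,n_1)$, then $L$, so that this is at most $1/4$ for small $t$. Then $\cM_tu$ is within $1/2$ of a constant. As $\cM_t1=1$, the operator $\cM_t$ has norm at most $1/2$ modulo constants. It is also bounded uniformly in $t$. Hence there are constants $c_t(u)$ with $\|\cM_t^ku-c_t(u)\|\le C2^{-k}\|u\|$.

By \eqref{eq:gibbs}, every $u$-Gibbs state $\nu$ of $\phi_t$ is a bounded form on $\mathcal B$. By invariance, $\nu(u)=c_t(u)$, so $\nu$ is unique. Since $\mu$ is also bounded on $\mathcal B$, (ii) follows.
\end{proof}

\section{S3 algorithm decomposition}\label{sec:decomposition}

In this section we prove Theorem \ref{thm:S3}. We write $\nabla$ for the derivative along unstable leaves, and $\|\cdot\|_{1+\alpha}$ for the supremum of the $\cC^{1+\alpha}$ norms on unstable plaques. For $x\in K$, we set $x_j=\phi^jx$.

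\subsection{Unstable contribution}

Let $Z$ be a continuous vector field on $K$, tangent to $E_u$, with $\|Z\|_{1+\alpha}<\infty$. Set $\rho_Z=-\operatorname{div}_uZ-Z\log\varrho$, where $\operatorname{div}_u$ is the Riemannian divergence on the leaves. Integration by parts in lamination boxes gives $\mu(Zg)=\mu(g\rho_Z)$ for $g\in\cC^1$; the derivatives of the partition of unity cancel. Notice that $|\rho_Z|\le C(|Z|+|\nabla Z|)$.

\begin{lemma}\label{lem:unstable}
We have $|\mu(\rho_Z\,f\circ\phi^n)|\le C\theta^n\|Z\|_{1+\alpha}\|f\|_{\cC^1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:gibbs}, the form $\ell(u)=\mu(\rho_Zu)$ has norm at most $C\|Z\|_{1+\alpha}$ on $\mathcal B$. By Proposition \ref{prop:spectral}(i), we have $\cK_0^{Nk}=\sum_\omega\omega^k\pi_\omega+O(\theta^k)$, where the sum is over finitely many eigenvalues of modulus $1$ and the $\pi_\omega$ are the spectral projectors. It is enough to prove that $\ell(\pi_\omega u)=0$ for $u\in\cC^1$, and to apply this to $u=f\circ\phi^j$ with $j<N$.

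By von Neumann's theorem, the Ces\`aro averages of $\omega^{-k}u\circ\phi^{Nk}$ and of $\omega^ku\circ\phi^{-Nk}$ have the same limit in $L^2(\mu)$. Thus $\ell(\pi_\omega u)$ is the Ces\`aro limit of $\omega^k\mu(Z(u\circ\phi^{-Nk}))$. This sequence is $O(\lambda^{Nk})$, because $Z$ is tangent to $E_u$.
\end{proof}

\subsection{Coboundary contribution}

Let $V_k=(\cP\phi_*)^kX$ and $Y_k=\cQ\phi_*V_k$, so that $\phi_*V_k=V_{k+1}+Y_k$.

\begin{lemma}\label{lem:Lp}
We have $\|Y_k\|_{1+\alpha}\le C\Lambda^k$. If $1\le p<\kappa$, then $\|V_k\|_{L^p(\mu)}+\|\rho_{Y_k}\|_{L^p(\mu)}\le C\theta^k$.
\end{lemma}

\begin{proof}
The first bound holds because $\cQ$ and $\dd\phi$ are uniformly $\cC^{r-1}$ on plaques. Let $\Phi(x)=\cP(\phi x)\dd_x\phi$. Its $m$-fold product along an orbit is $\Phi^{(m)}(x)=\cP(x_m)\dd_x\phi^m$ for $m\ge1$, so $|V_k(x_k)|\le CA_k(x)$. Differentiating $V_{k+1}\circ\phi=\Phi V_k$ along the leaves and iterating, we get
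\begin{multline*}
\nabla V_k(x_k)=\Phi^{(k)}(x)\,\nabla X(x)\,(\dd_x\phi^k|E_u)^{-1}\\
+\sum_{j<k}\Phi^{(k-j-1)}(x_{j+1})\,\big((\nabla\Phi)V_j\big)(x_j)\,(\dd_{x_j}\phi^{k-j}|E_u)^{-1}.
\end{multline*}
By \eqref{eq:PH}, this gives $|\nabla V_k(x_k)|\le C\sum_{j\le k}\lambda^{k-j}A_j(x)$. The same bound then holds for $|\rho_{Y_k}(x_{k+1})|$. We conclude by the invariance of $\mu$ and the definition of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S3}]
By Lemma \ref{lem:Lp}, the series $V=\sum V_k$, $Y=\sum Y_k$ and $\rho_Y=\sum\rho_{Y_k}$ converge in $L^p(\mu)$. They satisfy the identities of Steps 2 and 3. Let $c_{k,m}=\mu(\rho_{Y_k}f\circ\phi^m)$. Lemmas \ref{lem:unstable} and \ref{lem:Lp} give
\[
|c_{k,m}|\le C\min(\theta^k,\Lambda^k\theta^m)\le C\theta_1^{k+m}
\]
for some $\theta_1<1$, by taking a weighted geometric mean. By invariance,
\[
\mu(V_k(f\circ\phi^{m+1}))=\mu((\phi_*V_k)(f\circ\phi^m))=\mu(V_{k+1}(f\circ\phi^m))+c_{k,m}.
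\]
Hence $\mu(X(f\circ\phi^n))=\mu(V_nf)+\sum_{k+m=n-1}c_{k,m}$. This is exponentially small in $n$, and so is $\mu(\rho_Yf\circ\phi^n)=\sum_kc_{k,n}$. Summing over $n$ gives \eqref{eq:S3}.
\end{proof}

\section{Expansion of the response}\label{sec:response}

Let $s$ and $f$ be as in Theorem \ref{thm:response}. The main result of this section is a finite-time Taylor formula whose remainder grows only polynomially in time.

\begin{prop}\label{prop:taylor}
There is $p$ with $s<p<\min(r-1,\lfloor s\rfloor+1)$ such that, for $n\ge1$ and $|t|\le t_0$,
\[
|\mu(f\circ\phi_t^n)-Q_n(t)|\le Cn^{2p+1}|t|^p.
\]
Here $t_0>0$ is independent of $n$, and $Q_n$ is the Taylor polynomial of degree $\lfloor s\rfloor$ of $t\mapsto\mu(f\circ\phi_t^n)$ at $0$.
\end{prop}

We first explain how Theorem \ref{thm:response} follows.

\begin{proof}[Proof of Theorem \ref{thm:response}]
The operator $\cM_t^k$ is a convex combination of the $\cK_t^n$ with $k\le n\le Ck$, with coefficients independent of $t$. Let $\widetilde Q_k$ be the same combination of the $Q_n$. By Propositions \ref{prop:spectral} and \ref{prop:taylor}, after decreasing $t_0$,
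\[
|\mu_t(f)-\widetilde Q_k(t)|\le Ck^{2p+1}|t|^p+C2^{-k}.
\]
Thus $|\widetilde Q_{k+1}-\widetilde Q_k|\le Ck^{2p+1}2^{-k}$ on the interval $|t|\le t_k:=t_02^{-k/p}$. The coefficient of $t^j$ in this difference is therefore $O(k^{2p+1}2^{-k(1-j/p)})$. As $j<p$, the $\widetilde Q_k$ converge to a polynomial $Q$, and $|Q-\widetilde Q_k|\le Ck^{2p+1}2^{-k}$ for $|t|\le t_k$. Choosing $k$ with $t_{k+1}<|t|\le t_k$, we get
\[
\mu_t(f)=Q(t)+O\big(|t|^p\,\big|\log|t|\big|^{2p+1}\big)=Q(t)+o(|t|^s).
\]
If $s\ge1$, then $\kappa>1$ and $Q_n'(0)=\sum_{j<n}\mu(X(f\circ\phi^j))$. Hence $Q'(0)=\Psi_\phi(X,f)$, and Theorem \ref{thm:S3} applies.
\end{proof}

\begin{remark}\label{rem:zero}
If $f$ vanishes near the support of $\mu$, then all the $Q_n$ vanish, and so does $Q$.
\end{remark}

\subsection{Weights along an orbit}

We will shadow the orbit $x_0,\dots,x_n$ by an orbit of $\phi_t$, for $|t|$ up to about $1/R$. The error at time $j$ will be measured against a weight $w_j$. The quantity $v_j$ below accounts for the linear and the quadratic source terms.

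\begin{lemma}\label{lem:weights}
There is $p>s$ such that, for every $n\ge1$, there are continuous functions $1\le w_j\le R$ on $K$, $0\le j\le n$, with $\mu(R^p)\le Cn$ and the following property. Setting $v_j=1+w_j^2/R$, we have, for $0\le j\le k\le n$,
\begin{equation}\label{eq:weights}
A_{k-j}(x_j)\,v_j\le Cw_k,\qquad\|(\dd_{x_j}\phi^{k-j}|E_u)^{-1}\|\,w_k\le Cw_j,
\end{equation}
and $w_j\le Cw_{j+1}$ for $j<n$.
\end{lemma}

\begin{proof}
Fix $0<q<\kappa_*$, with $q>s$ if $s<\kappa_*$. Take $N$ as in the definition of $\kappa_*$ for the exponent $q$, so large that $\max(1,A_N)\|(\dd\phi^N|E_u)^{-1}\|\le1$. Set
\[
W_0=1,\quad W_{l+1}=\max(1,A_N(x_{lN})W_l),\quad\hat w_j=W_{\lfloor j/N\rfloor},\quad R_*=\max_{j\le n}\hat w_j.
\]
Then $W_l$ is the maximum over $l'\le l$ of $\prod_{l'\le i<l}A_N(x_{iN})$, so $\mu(R_*^q)\le Cn$ by invariance. Since $A_N$ is bounded above and below, we have $A_{k-j}(x_j)\le C\hat w_k/\hat w_j$ and $\hat w_j\le C\hat w_{j+1}$. By the choice of $N$, the $\hat w_j$ satisfy the second inequality in \eqref{eq:weights}. If $s<\kappa_*$, we take $p=q$, $w_j=\hat w_j$ and $R=R_*$, which works because $v_j\le2w_j$.

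Assume now that $s\le\kappa/2$. Choose $m>2s/q$, let $\epsilon=9^{-m}/6$, and choose $p>s$ with $p':=(2-\epsilon)p<2s$. Set
\[
b=\max\Big(2,\ \max_{j\le k\le n}A_{k-j}(x_j),\ R_*^{1/m}\Big).
\]
Since $p'<\kappa$ and $p'/m<q$, we have $\mu(b^{p'})\le Cn$. Let $u_j=\log\hat w_j/\log b\in[0,m]$ and $\psi_j=\epsilon9^{u_j}\in[\epsilon,1/6]$. Define
\[
w_j=b^{1+\psi_j},\qquad R=b^{2-\epsilon}.
\]
Then $1\le w_j\le R$ and $\mu(R^p)\le Cn$. For fixed $b$, the number $\log w_j$ is a non-decreasing $1$-Lipschitz function of $\log\hat w_j$. So $w_k/w_j\le\max(1,\hat w_k/\hat w_j)$ for all $j$ and $k$. This gives the second inequality in \eqref{eq:weights} and $w_j\le Cw_{j+1}$.

For the first inequality, notice that $A_{k-j}(x_j)\le b\le w_k$ and $w_j^2/R=b^{\epsilon+2\psi_j}\le b^{3\psi_j}$. If $u_k-u_j\ge1/2$, then $3\psi_j\le\psi_k$, so $A_{k-j}(x_j)w_j^2/R\le b^{1+\psi_k}=w_k$. Otherwise $A_{k-j}(x_j)\le Cb^{1/2}$ and $3\psi_j\le1/2$, so this product is at most $Cb\le Cw_k$.
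\end{proof}

Since $R\ge1$, we may decrease $p$ so that $p<\min(r-1,\lfloor s\rfloor+1)$.

\subsection{Shadowing}

Let $\gamma$ be an unstable plaque as in \eqref{eq:gibbs}, for $\nu=\mu$. For a small $\epsilon>0$, independent of $n$, define
\[
\tau(y)=\frac{\epsilon^2}{n^2R(\gamma(y))},\qquad G_t=\{y\in B_{2\delta}:|t|<\tau(y)\}.
\]

\begin{lemma}\label{lem:shadow}
If $\epsilon$ is small enough, there are injective $\cC^1$ maps $h_t:G_t\to B_{3\delta}$ with $h_0=\mathrm{id}$ and $|h_t(y)-y|<\delta$ such that, for each $y\in B_{2\delta}$, the functions
\[
h_t(y),\qquad\phi_t^n\gamma(h_t(y)),\qquad\log|\det\dd h_t(y)|
\]
of the variable $\vartheta=t/\tau(y)\in(-1,1)$ have $\cC^{r-1}$ norms at most $C$.
\end{lemma}

\begin{proof}
Let $x=\gamma(y)$. We look for an orbit $z_j=x_j+\xi_j$ of $\phi_t$ such that $z_0$ lies on the plaque and $\xi_n$ is orthogonal to $E_u(x_n)$. Write $\xi=\xi^u+\xi^{cs}$ according to the splitting, and $L_j=\dd_{x_j}\phi$. Near $x$, the plaque is a graph $\xi^{cs}=\psi(\xi^u)$, where $\psi$ is bounded in $\cC^r$ and vanishes at $0$ together with its derivative. The equations are
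\begin{equation}\label{eq:BVP}
\xi_0^{cs}=e_{-1},\qquad\xi_{j+1}=L_j\xi_j+e_j\quad(0\le j<n),\qquad\cQ(x_n)\xi_n=0,
\end{equation}
with $e_{-1}=\psi(\xi_0^u)$ and $e_j=\phi_t(x_j+\xi_j)-x_{j+1}-L_j\xi_j$.

\emph{The linear problem.} For given $e$, the solution $\xi=\mathcal Ge$ of \eqref{eq:BVP} is
\begin{align*}
\xi_k^{cs}&=\sum_{j=-1}^{k-1}\dd_{x_{j+1}}\phi^{k-j-1}e_j^{cs},\\
\xi_k^u&=-(\dd_{x_k}\phi^{n-k}|E_u)^{-1}\cQ\xi_n^{cs}-\sum_{j=k}^{n-1}(\dd_{x_k}\phi^{j+1-k}|E_u)^{-1}e_j^u.
\end{align*}
Use the norms $\|\xi\|=\max_jR|\xi_j|/w_j$ and $\|e\|'=\max_jR|e_j|/v_j$, with $v_{-1}=v_0$. Since $v_j\le Cv_{j+1}\le Cw_{j+1}$, the bounds \eqref{eq:weights} give $\|\mathcal G\|\le Cn$.

\emph{The nonlinear problem.} Write $e=\mathcal N(Rt,\xi)$. A unit increment of $(Rt,\xi)$ changes $(t,\xi_j)$ by at most $Cw_j/R$, where $w_j/R\le1$. Moreover $1/R\le v_j/R$ and $(w_j/R)^2\le v_j/R$. Each $e_j$ vanishes at $(t,\xi_j)=(0,0)$ together with its $\xi_j$-derivative. It follows that, for the norms above, $\mathcal N$ has $\cC^r$ norm at most $C$ on a ball of fixed radius, with $\mathcal N(0,0)=0$ and $\partial_\xi\mathcal N(0,0)=0$. Setting $\xi=\epsilon\zeta/n$, our equations become
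\[
\zeta=\frac n\epsilon\,\mathcal G\,\mathcal N\Big(\frac{\epsilon^2\vartheta}{n^2},\frac{\epsilon\zeta}n\Big).
\]
The right hand side has $\cC^r$ norm at most $C\epsilon$ for $|\vartheta|\le1$ and $\|\zeta\|\le1$. For small $\epsilon$, the contraction principle with parameters gives a unique solution in this ball, with $\cC^r$ norm at most $C\epsilon$ in $\vartheta$. Its constants do not depend on the dimension. Hence
\begin{equation}\label{eq:xi}
\|\vartheta\mapsto\xi_j\|_{\cC^r}\le C\epsilon^2/n\qquad(0\le j\le n).
\end{equation}
Define $h_t(y)$ by $z_0=\gamma(h_t(y))$. It depends continuously on $(t,y)$, and the first two bounds of the lemma follow from \eqref{eq:xi}.

\emph{Injectivity.} Suppose $h_t(y)=h_t(\tilde y)$. The $\phi$-orbits of $x$ and $\tilde x=\gamma(\tilde y)$ stay $C\epsilon^2$-close up to time $n$. On an unstable plaque of fixed size, the leaf distance and the Euclidean distance are comparable. So, by induction on $j$, the point $\tilde x_j$ lies in the plaque centered at $x_j$. Let $\mathrm{pr}$ be the nearest point projection on the plaque centered at $x_n$. Then $x_n=\mathrm{pr}(z_n)=\tilde x_n$, and hence $y=\tilde y$.

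\emph{The Jacobian.} Let $P_j$ be the tangent plane of $\phi_t^j\circ\gamma$ at $z_j$. We seek it as the graph of a map $\Theta_j:E_u(x_j)\to E_{cs}(x_j)$. Then $\Theta_0=\dd\psi(\xi_0^u)$ and
\[
\Theta_{j+1}=L_j\Theta_j(L_j|E_u)^{-1}+\mathcal N_j'(\dd_{z_j}\phi_t-L_j,\Theta_j),
\]
where the $\mathcal N'_j$ are uniformly smooth near $0$ and $\mathcal N_j'(0,\cdot)=0$. By \eqref{eq:PH}, the solution operator of the linear recursion is bounded in the supremum norm. By \eqref{eq:xi}, $\Theta_0$ and $\dd_{z_j}\phi_t-L_j$ have $\cC^{r-1}$ norm at most $C\epsilon^2/n$ in $\vartheta$. The contraction principle gives the same bound for all the $\Theta_j$.

We have $\dd_{z_n}\mathrm{pr}=(I-\mathsf S(\xi_n))^{-1}\cQ(x_n)$, where the shape operator $\mathsf S(\xi)$ at $x_n$ is linear in $\xi$ with bounded coefficients. This map is invertible on $P_n$. Near $y$, the continuous map $h_t$ is a right inverse of the $\cC^1$ local diffeomorphism $\gamma^{-1}\circ\phi^{-n}\circ\mathrm{pr}\circ\phi_t^n\circ\gamma$. So $h_t$ is $\cC^1$ and, with $J$ denoting $d_u$-dimensional Jacobians,
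\[
\log|\det\dd h_t(y)|=\log\frac{J\gamma(y)}{J\gamma(h_ty)}+\sum_{j<n}\log\frac{J(L_j|E_u)}{J(\dd_{z_j}\phi_t|P_j)}-\log J(\dd_{z_n}\mathrm{pr}|P_n).
\]
Each of these $n+2$ terms vanishes at $\vartheta=0$ and has $\cC^{r-1}$ norm at most $C\epsilon^2/n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:taylor}]
Write $\mu$ as in \eqref{eq:gibbs}. For $y\in G_t$, set
\[
F(t,y)=f(\phi_t^n\gamma(h_ty))\,g(h_ty)\,|\det\dd h_t(y)|,\qquad I_f(t)=\int\!\!\int_{G_t}F(t,y)\,\dd y\,\dd\fm.
\]
Since $h_t$ is injective, $I_f(t)$ is the part of the integral $\mu(f\circ\phi_t^n)=\int\ell_{\gamma,g}(f\circ\phi_t^n)\,\dd\fm$ that comes from the sets $h_t(G_t)$. As $g\ge0$, it follows that
\begin{equation}\label{eq:missing}
|\mu(f\circ\phi_t^n)-I_f(t)|\le\|f\|_\infty\,(1-I_1(t)).
\end{equation}

Let $T(t,y)$ be the Taylor polynomial of degree $\lfloor s\rfloor$ of $F(\cdot,y)$ at $0$. By Lemma \ref{lem:shadow}, its $j$-th coefficient is at most $C\tau(y)^{-j}$, and $|F-T|\le C|t/\tau(y)|^p$ for $y\in G_t$. For $y\notin G_t$ we have $|t|\ge\tau(y)$, so $|T|\le C|t/\tau(y)|^p$. Let $T_f(t)=\int\!\int_{B_{2\delta}}T\,\dd y\,\dd\fm$. The inequality in \eqref{eq:gibbs} and Lemma \ref{lem:weights} give
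\begin{equation}\label{eq:If}
|I_f(t)-T_f(t)|\le Cn^{2p}\mu(R^p)\,|t|^p\le Cn^{2p+1}|t|^p.
\end{equation}

The function $R$ is bounded on $K$. So, for $t$ small depending on $n$, we have $G_t=B_{2\delta}$, and $h_t(G_t)\supseteq B_\delta$ by Brouwer's theorem. For these $t$, we thus have $I_f(t)=\mu(f\circ\phi_t^n)$. Then \eqref{eq:If} shows that $T_f=Q_n$ and, for $f=1$, that $T_1=1$. Now \eqref{eq:If} with $f=1$ bounds the right hand side of \eqref{eq:missing} for all $|t|\le t_0$, which ends the proof.
\end{proof}

\section{Sharpness of the moment conditions}\label{sec:sharp}

We prove Theorem \ref{thm:sharp} with skew products over a solenoid. The base map is $(x,v)\mapsto(dx,\epsilon'v+\frac12e^{2i\pi x})$ on the product of $\T=\R/\mathbb Z$ with the unit disc. Here $d\ge3$ is an integer, and $\epsilon'$ is chosen last and very small. The fibre maps depend on the base only through $x$. They are triangular, and the diagonal entries of their derivatives are positive and bounded by a constant less than $d$. So the skew products are embeddings and satisfy \eqref{eq:PH}, with $E_{cs}=\ker\dd x$. We use the product metric.

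Every $u$-Gibbs state projects to Lebesgue measure on $\T$. Under it, the past $x_0,x_{-1},\dots$ is therefore a stationary Markov chain with transition operator
\[
\mathcal Lh(x)=\frac1d\sum_{dx'=x}h(x'),
\]
and this past determines $v$. We write $\E$ and $\mathbb P$ for expectation and probability. Fix a smooth odd function $\varsigma$, concave on $[0,\infty)$, with $\varsigma'>0$, $|\varsigma|\le2$ and $\varsigma(y)=y$ for $|y|\le1$. For $y>0$, we have $\min(y,1)\le\varsigma(y)\le y$ and $\varsigma'(y)\le\varsigma(y)/y$.

\subsection{One-dimensional center}

The first example is a smooth version of Kesten's recursion \cite{Kes73}. As in \cite{Zha18}, differentiability is lost through rare excursions along which the center expands.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
Take $d=3$ and $a(x)=(1+c\cos2\pi x)^{1/p}$, with $0<c<1$ so small that $a\le2$. On the fibre $(-6,6)$, let
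\[
y\mapsto a(x)\varsigma(y)+t.
\]
We have $\mathcal L(a^p)=1$. The function $a$ is never constant on the three preimages of a point, so $\sup\mathcal L(a^q)<1$ for $0<q<p$, by strict concavity. Let $\Pi_n=\prod_{j=1}^na(x_{-j})$. Then $\Pi_n^p$ is a martingale of mean $1$, and $\E\Pi_n^q\le\theta^n$ for $q<p$. In particular $\Pi_n\to0$ almost surely.

At $t=0$, we have $|y_0|\le6\Pi_n$, so there is a unique $u$-Gibbs state and it is carried by $\{y=0\}$. There, $\mu(A_n^q)$ is comparable to $\E\Pi_n^q$. Hence (MC) holds and $\kappa=p$. Applying the same argument to the positive and negative parts of $y$, we see that, $\mu_t$-almost surely, $y\le0$ if $t\le0$ and $y\ge t$ if $t>0$.

Let $0<t<1$, and let $m$ be the first time at which $\Pi_m\notin(1/2,1/t)$. Optional stopping gives $1\le2^{-p}+(2/t)^p\,\mathbb P(\Pi_m\ge1/t)$, so that
\begin{equation}\label{eq:tail}
\mathbb P(\Pi_m\ge1/t)\ge C^{-1}t^p.
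\end{equation}
On this event, the inequality $y_{j+1}\ge a(x_j)\min(y_j,1)$ yields
\[
y_0\ge\min(\Pi_1,\dots,\Pi_m,\Pi_my_{-m})\ge1/2.
\]
Let $f=f(y)\ge0$ be smooth, equal to $0$ for $y\le1/4$ and to $1$ for $y\ge1/2$. Then $\mu_t(f)=0$ for $t\le0$ and $\mu_t(f)\ge C^{-1}t^p$ for $t>0$. This excludes an expansion of order $p$.

Finally, $X=\partial_y$ is orthogonal to $E_u$ on the support of $\mu$, so $V=\sum_{n\geq0}\Pi_n\,\partial_y$. By \eqref{eq:tail}, $V\notin L^p(\mu)$. If $p=1$, every term of Ruelle's series for the observable $y$ equals $\E\Pi_n=1$.
\end{proof}

\begin{remark}\label{rem:open}
Take $1<q<p$ in this example. Since $\varsigma'\le1$, we have $A_n^0\le C\prod_{j<n}a(x_j)$ along every admissible disc. This product has bounded distortion on the $O_i$, so $Z_n^0(q)\le C\theta^n$. For a fixed large $n$, this bound persists under $\cC^2$-small perturbations. The proofs of \eqref{eq:kappa} and of Proposition \ref{prop:spectral}(ii) use only $\cC^2$-closeness to $\phi$. So every $\cC^r$ map close to $\phi$ satisfies (MC) with $\kappa_*\ge q>1$, and has linear response given by \eqref{eq:S3}. The bundle $E_{cs}$ of such a map is not uniformly contracted, because $a(0)>1$.
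\end{remark}

\subsection{Higher dimensional center}

In the second example, coordinates $z_1,\dots,z_k$ record a single rare event. This record later allows $k$ other coordinates to expand, one after the other, at a small additional cost in probability. These expansions do not multiply in the derivative, but they do so through the quadratic terms.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
Decreasing $s$, we may assume that $\lfloor s\rfloor=\lfloor p/2\rfloor$. Choose $q>p$ and $k\ge2$ with $q/(2-2^{1-k})<s$. Let $\epsilon$ be small and $\Gamma=\epsilon^{-1/q}>2$.

Choose disjoint closed arcs $I_0,\dots,I_k$ of length $1/(2k+2)$, and a closed arc $J^+$ of length $2\epsilon$ disjoint from them. Let $J$ be the middle half of $J^+$. Take $d>\Gamma$ so large that each of these arcs, of length $l$ say, contains a proportion between $l/2$ and $2l$ of the preimages of any point. For $1\le i\le k$, choose a smooth $a_i:\T\to[\Gamma^{-1},\Gamma]$ with
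\[
a_i=\Gamma^{-1}\text{ on }J,\qquad a_i\ge1\text{ off }J^+,\qquad a_i=\Gamma\text{ on }I_i,\qquad a_i=1\text{ on }I_j\ (j\ne i).
\]
Choose a smooth $b:\T\to[0,4]$, equal to $4$ on $I_0$ and to $0$ on $J\cup I_1\cup\dots\cup I_k$. On the cube $(-2\Gamma-6,2\Gamma+6)^{2k}$, define the fibre map by
\begin{align*}
z_i'&=a_i(x)\varsigma(z_i)+b(x),\\
y_1'&=c_1\varsigma(y_1)+t,\qquad y_i'=c_i\varsigma(y_i)+\varsigma(y_{i-1})^2\quad(i\ge2),
\end{align*}
where $c_i=a_i(x)\varsigma(z_i)/(2z_i)$ is smooth and positive. We write $z_i(j)$ for the value of $z_i$ at time $j$.

\emph{The $u$-Gibbs state.} Almost surely, the past visits $I_0$ infinitely often. After such a visit $z_i\in[2,6]$, and positivity is preserved. So $z_i>0$ almost surely. For $z_i>0$,
\begin{equation}\label{eq:z}
\frac{\partial z_i'}{\partial z_i}\le2^{-\mathbf 1_{I_0}(x)}\frac{z_i'}{z_i},\qquad c_i\le\frac{z_i'}{2z_i}.
\end{equation}
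The first inequality says that the map does not expand the coordinate $\log z_i$, and contracts it by $1/2$ over $I_0$. So $z_i$ is determined by the past of $x$. By the second one, the product of the $c_i$ between times $-n$ and $0$ is at most $2^{-n}z_i(0)/z_i(-n)$, which tends to $0$ along a subsequence. At $t=0$, this gives successively $y_1=0,\dots,y_k=0$, so the $u$-Gibbs state is unique. For $t>0$, it gives $y_i\ge0$ almost surely.

\emph{The moments.} Where $y=0$, the derivative of the fibre map is diagonal. If $N_n$ is the number of $j\in[0,n)$ with $x_j\in I_0$, then \eqref{eq:z} gives
\[
A_n\le C2^{-N_n}\max_iz_i(0)^{-1}.
\]
We have $1/z_i'\le a_i^{-1}(1+1/z_i)$. Iterating back to a time at which $z_i\ge2$ gives
\[
z_i(0)^{-1}\le2\sum_{l\ge1}\prod_{j=1}^la_i(x_{-j})^{-1}.
\]
Since $\epsilon\Gamma^p\to0$ as $\epsilon\to0$, we have for small $\epsilon$
\[
\sup\mathcal L(a_i^{-p})\le1+4\epsilon\Gamma^p-\frac{1-\Gamma^{-p}}{4k+4}<1.
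\]
Hence $\E[z_i(0)^{-p}\mid x_0]\le C$. Moreover $N_n$ is a function of $x_0$, and $\E\,2^{-pN_n}\le(\sup\mathcal L(2^{-p\mathbf 1_{I_0}}))^n\le\theta^n$. Thus $\mu(A_n^p)\le C\theta^n$, so (MC) holds and $\kappa\ge p$.

\emph{The response.} Let $t>0$. Consider the event that the past of $x_0$ ends with $n+1$ steps in $J$, followed by $n$ steps in $I_1$, then $n$ steps in $I_2$, and so on up to $I_k$. Its probability is at least
\[
P_n=(\epsilon/2)^{n+1}(4k+4)^{-kn}.
\]
After the steps in $J$, each $z_i$ is at most $\Gamma^{-n}$. It then stays constant until the steps in $I_i$, during which $z_i\le1$ and $c_i=\Gamma/2$. Let $u_i$ be the value of $\min(1,y_i)$ at the end of these steps, and let $\rho=(\Gamma/2)^{n-1}$. The first of the steps in $I_i$ gives $y_1\ge t$ if $i=1$, and $y_i\ge u_{i-1}^2$ if $i\ge2$. Each of the others gives $y_i'\ge(\Gamma/2)\min(1,y_i)$. Therefore $u_1\ge\min(1,\rho t)$ and $u_i\ge\min(1,\rho u_{i-1}^2)$, so that
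\[
u_k\ge\min\big(1,\rho^{2^k-1}t^{2^{k-1}}\big).
\]
For $t_n=\rho^{-(2-2^{1-k})}$, we get $y_k\ge1$ at time $0$. Let $f=f(y_k)\ge0$ be smooth, equal to $0$ for $y_k\le1/2$ and to $1$ for $y_k\ge1$. Then $\mu_{t_n}(f)\ge P_n$, and
\[
\lim_{n\to\infty}\frac{\log P_n}{\log t_n}=\frac{\log(2/\epsilon)+k\log(4k+4)}{(2-2^{1-k})\log(\Gamma/2)}.
\]
As $\epsilon\to0$, this tends to $q/(2-2^{1-k})<s$. So we may fix $\epsilon$ such that $\mu_{t_n}(f)\ge t_n^s$ for large $n$.

On the other hand, Theorem \ref{thm:response} and Remark \ref{rem:zero} give $\mu_t(f)=o(|t|^{p/2})$. The polynomial in an expansion of order $s$ has degree at most $p/2$, so it would have to vanish. This contradicts $\mu_{t_n}(f)\ge t_n^s$.
\end{proof}

\end{document}
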